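\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
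\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\tr}{^{\top}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}

\title{Asynchronous binary solutions to the three-dimensional\\ incompressible Euler--Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two bodies of incompressible, inviscid, self-gravitating fluid in $\R^3$ on a circular orbit. We construct smooth solutions that are stationary in the frame of the orbit although the bodies are not tidally locked, so that the fluid streams through the tidal bulges. The masses and densities are arbitrary. The spin of each body may be any multiple $\kappa\in(-1,1/3)$ of the orbital frequency, and a body with $\kappa=0$ is exactly irrotational. One body may be replaced by a point mass. The solutions exist for all large separations outside a set whose measure decays faster than any power of the separation. They are exact counterparts of the approximate Darwin--Riemann and Roche--Riemann ellipsoids. The problem has small divisors and is solved by a Nash--Moser iteration in Lagrangian variables.

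\medskip\noindent\textbf{Mathematics Subject Classification:} 35Q31, 35Q85, 35R35, 76B07, 85A30.
\end{abstract}

\tableofcontents

\section{Introduction and previous results}

Two fluid bodies in orbit raise tides on each other. If each body turns once per orbit, the whole system can rotate like a solid, and the Euler equations reduce to a hydrostatic relation. The existence theory for such \emph{synchronous} binaries goes back to Lichtenstein \cite{Lic}. For gaseous stars it was developed by McCann \cite{McC}, Jang and Seok \cite{JS} and Chen \cite{Chen}.

If the spin differs from the orbital frequency, the bulges travel through the fluid as a wave. The classical models of such \emph{asynchronous} binaries are the Roche--Riemann ellipsoids (a fluid body and a point mass) and the Darwin--Riemann ellipsoids (two fluid bodies), see \cite{Aiz,Cha,LRS}. They are not solutions of the equations of motion, because the potential of the companion is truncated at second order. The case of zero vorticity is of special interest. Viscosity is too weak to synchronize a pair of neutron stars \cite{BC,Koc}, and irrotational equilibria are therefore the standard model for such a pair before its merger \cite{Teu,GGTMB}. These equilibria have been studied by formal expansions and numerically.

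On the rigorous side, Miao and Shahshahani \cite{MS} analyzed the tidal energy in a time-dependent encounter of two liquid bodies. Steady asynchronous tides were constructed by Alonso-Or\'an, Kepka and Vel\'azquez \cite{AKV}, whose paper is our starting point. They treat a two-dimensional body and a particle of small mass, using conformal maps, the Grad--Shafranov method and the implicit function theorem. They note that the first two tools are not available in space. To our knowledge, no existence theorem for asynchronous binaries in three dimensions has been published, with or without vorticity.

In this paper we prove such a theorem for arbitrary masses. Three difficulties arise that are absent in \cite{AKV}.

First, there is no stream function. We look for flows with closed streamlines and take as the unknown a volume preserving map that carries circles to streamlines. For linear maps this is the ansatz behind Riemann's ellipsoids \cite{Cha}. Closed lines and reflection symmetry were used by Lortz \cite{Lor} to construct magnetostatic equilibria; see also the recent non-symmetric steady flows in \cite{GLT,Lan}.

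Second, there are small divisors. Surface oscillations of a liquid ball with spherical harmonic degree $l$ and azimuthal number $m$ resonate with the tide when, approximately,
\begin{equation}\label{eq:divisors}
\frac{4\pi\rho}{3}\,\frac{2l(l-1)}{2l+1}=m^2(1-\kappa)^2\Omega^2,\qquad |m|\le l .
\end{equation}
Here $\rho$ is the density, $\Omega$ the orbital frequency and $\kappa\Omega$ the spin. In the plane one has $|m|=l$, and only finitely many modes come close to resonance. In space infinitely many do. The closest earlier work on this kind of difficulty is the construction of doubly periodic gravity waves by Iooss and Plotnikov \cite{IP}; see also \cite{AM,FMT}. With surface tension the small divisors disappear, see \cite{BJL} for rotating waves on a drop. In \cite{IP} the linearized operator on the torus is conjugated to constant coefficients, up to a smoothing remainder. In our problem the surface flow has stagnation points, and the vorticity makes the operator nonlocal along streamlines. We construct instead an elliptic operator that almost commutes with the linearized operator.

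Third, the limit of large separation is singular, since $\Omega^2$ multiplies the term of highest order and has the same size as the tidal force.

\subsection{Setting of the problem}

The gravitational constant is set to one, and $Jx=e_3\times x$. We fix masses $M_1,M_2>0$ and put $M=M_1+M_2$. We study two cases.
\begin{enumerate}
\item[(A)] Both bodies are fluid.
\item[(B)] The first body is fluid and the second is a particle at a point $X$ of the $x_1$-axis.
\end{enumerate}
A fluid body occupies a domain $E_i\subset\R^3$ and has a given constant density $\rho_i>0$. We define $r_i$ by $M_i=\frac43\pi\rho_ir_i^3$. The gravitational potential is $U=U_1+U_2$, where $U_i(x)=-\rho_i\int_{E_i}|x-x'|^{-1}dx'$ for a fluid body and $U_2(x)=-M_2|x-X|^{-1}$ for the particle.

In a frame rotating about the $x_3$-axis with angular speed $\Omega>0$, a stationary configuration with velocity $v$ and pressure $p$ satisfies, for each fluid body,
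\begin{equation}\label{eq:EP}
\begin{cases}
(v\cdot\nabla)v+2\Omega Jv+\Omega^2J^2x=-\nabla(p/\rho_i+U)&\text{in }E_i,\\
\dv v=0&\text{in }E_i,\\
n\cdot v=0,\quad p=0&\text{on }\partial E_i,\\
\rho_i|E_i|=M_i .
\end{cases}
\end{equation}
Here $n$ is the outer unit normal. In Case (B) we add Newton's law
\begin{equation}\label{eq:Newton}
\Omega^2X=\nabla U_1(X).
\end{equation}
The vorticity in the inertial frame is $\curl v+2\Omega e_3$.

Our parameter is the separation $d$ that corresponds to $\Omega$ by Kepler's law. We write
\begin{equation}\label{eq:Kepler}
\delta=\frac1d,\qquad \eps=\Omega^2=M\delta^3,\qquad c_1=-\frac{M_2}{M}\,d\,e_1,\qquad c_2=\frac{M_1}{M}\,d\,e_1 .
\end{equation}
We look for solutions in which $E_i$ is close to the ball of radius $r_i$ about $c_i$ and spins in the inertial frame with angular speed close to $\kappa_i\Omega$. The numbers $\kappa_i$ are fixed and satisfy
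\begin{equation}\label{eq:kappa}
-1<\kappa_i<\tfrac13,\qquad\text{or equivalently}\qquad 2|\kappa_i|<|\kappa_i-1| .
\end{equation}

Section \ref{sec:ref} reformulates the problem and states the main result, Theorem \ref{thm:main}. Section \ref{sec:pre} introduces the classes of operators that we use. In Section \ref{sec:der} we compute the Fr\'echet derivative and reduce it to a symmetric operator on the boundary, which we invert in Section \ref{sec:inv}. Section \ref{sec:proof} contains the iteration and the proof of the main result.

\section{Reformulation of the problem and main result}\label{sec:ref}

\subsubsection*{Lagrangian parametrization}

Let $B_i=\{z\in\R^3:|z|\le r_i\}$ and $\Sp_i=\partial B_i$. We write $B$ and $\Sp$ for the disjoint unions over the fluid bodies, and we regard $\rho,\kappa,c$ as locally constant functions on $B$.

Let $T$ be the vector field $z\mapsto Jz$. For a function or tensor field $f$ we put
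\begin{equation}\label{eq:Z}
\Pi_0f=\frac1{2\pi}\int_0^{2\pi}(e^{tJ})^*f\,dt,\qquad Zf=\frac1{2\pi}\int_0^{2\pi}(t-\pi)(e^{tJ})^*f\,dt .
\end{equation}
Then $\Lie_TZ=Z\Lie_T=1-\Pi_0$ and $Z\Pi_0=0$, where $\Lie$ is the Lie derivative. On $L^2$ the operator $Z$ is skew and has norm one. We set
\[
\Pi=1-\Pi_0\ \text{ on }B_i\text{ if }\kappa_i\neq0,\qquad \Pi=1\ \text{ on }B_i\text{ if }\kappa_i=0 .
\]

We seek a map $\Phi:B\to\R^3$ close to the identity with $\det D\Phi=1$, and an axisymmetric function $\sigma$ close to $\kappa-1$. If $\kappa_i\neq0$ we fix $\sigma=\kappa_i-1$ on $B_i$, so $\sigma$ is an unknown only where $\kappa=0$. With $\tau=\sigma T$ we define
\begin{equation}\label{eq:ansatz}
E_i=c_i+\Phi(B_i),\qquad v(c+\Phi)=\Omega\,\tau\Phi .
\end{equation}
Vector fields act on $\R^3$-valued maps componentwise. The field $\tau$ is divergence free and tangent to the boundary, and hence so is $v$.

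\subsubsection*{Equation for the internal motion}

Let $W=(\tau+J)\Phi$ and consider the one-form $\alpha=W\cdot\dd\Phi$. The inertial velocity is $\Omega(W+Jc)$, and the left side of the first equation in \eqref{eq:EP} equals $\eps((\tau+J)W-c)$. Since $J$ is skew,
\[
\Lie_\tau\alpha=\tau W\cdot\dd\Phi+W\cdot\dd(W-J\Phi)=(\tau+J)W\cdot\dd\Phi+\tfrac12\dd|W|^2 .
\]
We require that $\Pi(\alpha-\dd\phi)=0$ for some function $\phi$. For $\kappa_i=0$ this says that the flow is irrotational. For $\kappa_i\ne0$ it says that the pulled-back vorticity $\dd\alpha$ is axisymmetric. In both cases $\Lie_\tau\alpha=\dd(\tau\phi)$, and so
\begin{equation}\label{eq:acc}
(\tau+J)W\cdot\dd\Phi=\dd\big(\tau\phi-\tfrac12|W|^2\big).
\end{equation}
Thus the acceleration is a gradient.

\subsubsection*{Interaction of the two bodies}

For a fluid body let $\mu_i$ be the image of the measure $\rho_i\,dz$ on $B_i$ under $\Phi$, and let $b_i=M_i^{-1}\int x_1\,d\mu_i$. In Case (B) we put $b_2=-M_1b_1/M_2$ and $X=c_2+b_2e_1$, and $\mu_2$ is the point mass $M_2$ at $b_2e_1$. The function
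\[
\Gamma_\delta(x)=\delta^{-2}\big(|e_1-\delta x|^{-1}-1-\delta x_1\big)
\]
is harmonic in $x$ and analytic up to $\delta=0$, with $\Gamma_0(x)=\frac12(3x_1^2-|x|^2)$. By \eqref{eq:Kepler},
\begin{equation}\label{eq:W0}
\begin{split}
\cW_0&:=-\delta^3\iint\Gamma_\delta(x-x')\,d\mu_1(x)\,d\mu_2(x')\\
&\phantom{:}=M_1M_2\delta-\iint\frac{d\mu_1(x)\,d\mu_2(x')}{|c_1+x-c_2-x'|}-\eps\sum_i\int c_i\cdot x\,d\mu_i .
\end{split}
\end{equation}
Let $\partial_{b_i}$ denote the derivative under translation of $\mu_i$ alone in the direction $e_1$. The defect in the balance of gravitational and centrifugal force on the body $i$ is measured by
\begin{equation}\label{eq:zeta}
\zeta_i=\eps^{-1}\partial_{b_i}\cW_0-M_ib_i .
\end{equation}
This is analytic up to $\delta=0$, where
\begin{equation}\label{eq:zeta0}
\zeta=-\mathsf A\begin{pmatrix}b_1\\ b_2\end{pmatrix},\qquad
\mathsf A=\begin{pmatrix}M_1&0\\0&M_2\end{pmatrix}+\frac{2M_1M_2}{M}\begin{pmatrix}1&-1\\-1&1\end{pmatrix}>0 .
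\end{equation}
In Case (B) this reads $\zeta_1=-\zeta_2=-3M_1b_1$.

At $\delta=0$ each body can be translated freely. We remove this degeneracy by a penalty term and set
\[
\cW=\cW_0+\tfrac12|\zeta|^2\ \text{ in Case (A)},\qquad \cW=\cW_0-\tfrac12\eps M_2b_2^2+\tfrac12|\zeta|^2\ \text{ in Case (B)}.
\]
We will show at the end that $\zeta=0$ for our solutions. We regard $\cW$ as a functional of the measures $\mu_i$ of the fluid bodies, each on its own copy of $\R^3$. Its first variation $V(x)$ and its symmetric second variation $\cW''(x,x')$ are smooth functions of all arguments, including $\delta$. By \eqref{eq:W0},
\begin{equation}\label{eq:V}
\zeta=0\quad\Longrightarrow\quad V(x)=U_j(c_i+x)-\eps\,c_i\cdot x+\text{const}\quad\text{on the $i$-th copy},\ j\neq i .
\end{equation}
In Case (B) we used here that the derivative of $\cW_0-\frac12\eps M_2b_2^2$ with respect to $b_2$ is $\eps\zeta_2$.

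\subsubsection*{Equation of the free boundary}

Define on $B_i$
\begin{equation}\label{eq:B}
\cB(z)=-\int_{B_i}\frac{\rho_i\,dz'}{|\Phi(z)-\Phi(z')|}+V(\Phi(z))+\eps\big(\tau\phi-\tfrac12|W|^2\big)(z).
\end{equation}
If $\zeta=0$, then by \eqref{eq:acc} and \eqref{eq:V} the first equation in \eqref{eq:EP} holds with $p(c+\Phi)=\rho\,(\text{const}-\cB)$. The pressure can be made to vanish on the boundary exactly when $\cB$ is constant on each $\Sp_i$.

\subsection{Notation}

\begin{itemize}
\item $\|\cdot\|_s$ is the norm of $H^s(B)$ or $H^s(\Sp)$. The pairing $\langle\cdot,\cdot\rangle$ is the bilinear $L^2$ pairing with weight $\rho$, and $R\tr$ is the corresponding transpose. We call $R$ symmetric if $R\tr=R$.
\item One-forms and vector fields on $B$ are identified by the Euclidean metric.
\item $\Pi_*$ subtracts from a function on $\Sp$ its mean on each $\Sp_i$.
\item \emph{The reflection} is the map $z_2\mapsto-z_2$. A tensor field invariant under $z_3\mapsto-z_3$ is called \emph{even} if the reflection preserves it and \emph{odd} if the reflection changes its sign. For example, $T$ is odd.
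\item For a family $f(\delta)$ defined on a closed set $I$, the norm $\|f\|_{s,I}$ is the larger of $\sup_I\|f\|_s$ and the Lipschitz constant of $f:I\to H^s$.
\item \emph{Smooth tame maps} are understood in the sense of Hamilton \cite{Ham}.
\item Constants $C$ may depend on $M_i,\rho_i,\kappa_i$. The letter $K$ denotes a quantity of the form $C\delta^{-C}$, and $K_s$ one of the form $C_s\delta^{-C_s}$.
\end{itemize}

\subsection{Main result and strategy towards the proof}

\begin{thm}\label{thm:main}
Consider Case (A) or Case (B), with arbitrary masses and densities and with $\kappa_i\in(-1,1/3)$. There is a closed set $\mathcal D\subset[1,\infty)$ with
\[
\big|[d,\infty)\setminus\mathcal D\big|=O(d^{-k})\quad\text{as }d\to\infty,\quad\text{for every }k\in\N,
\]
such that for each $d\in\mathcal D$ the system \eqref{eq:EP}, together with \eqref{eq:Newton} in Case (B), has a solution with $\Omega^2=Md^{-3}$ and the following properties.
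\begin{enumerate}
\item[(i)] The boundaries $\partial E_i$ are $C^\infty$, and $v,p$ are $C^\infty$ up to the boundary. The pressure is positive in $E_i$. The bodies are symmetric about the planes $x_2=0$ and $x_3=0$, and the center of mass is at the origin.
\item[(ii)] We have $\partial E_i=\{c_i+r_i(1+\eta_i(\omega))\omega:|\omega|=1\}$. With $j\ne i$, and in every $C^k$ norm as $d\to\infty$,
\begin{align*}
\eta_i(\omega)&=\frac{5r_i^3}{4M_id^3}\Big(M_j(3\omega_1^2-1)-\frac{M\kappa_i^2}{3}(3\omega_3^2-1)\Big)+O(d^{-4}),\\
v(x)&=(\kappa_i-1)\,\Omega\,J(x-c_i)+O(\Omega d^{-3})\quad\text{in }E_i .
\end{align*}
\item[(iii)] All streamlines are closed. The inertial vorticity in $E_i$ is $2\kappa_i\Omega e_3+O(\Omega d^{-3})$, and it vanishes identically if $\kappa_i=0$.
\end{enumerate}
\end{thm}

Let $\X$ be the space of smooth triples $u=(\Phi-\mathrm{id},\phi,\sigma-\kappa+1)$ on $B$ whose first entry is an even vector field, whose second entry is an odd function, and whose third entry is even, axisymmetric and zero where $\kappa\neq0$. For $u\in\X$ the form $\alpha$ is odd and $\cB$ is even. Let $\Y$ be the space of smooth triples consisting of an even function $f_1$ on $B$, an odd one-form $f_2=\Pi f_2$ on $B$, and an even function $f_3=\Pi_*f_3$ on $\Sp$. Near $(0,0)\in\X\times\R$ we define
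\begin{equation}\label{eq:F}
\F(u,\delta)=(\F_1,\F_2,\F_3)=\big(\log\det D\Phi,\ \Pi(\alpha-\dd\phi),\ \Pi_*(\cB|_\Sp)\big)\in\Y .
\end{equation}
Theorem \ref{thm:main} is deduced from the next statement, which also gives an asymptotic expansion to all orders.

\begin{thm}\label{thm:F}
There are $u^{(l)}\in\X$, $l\geq3$, with the following property. Let $k\geq4$ and let $\delta_0>0$ be sufficiently small, depending on $k$. Then there is a closed subset of $[\delta_0/2,\delta_0]$, whose complement in this interval has measure at most $\delta_0^k$, on which $\F(u,\delta)=0$ has a solution $u\in\X$ with
\[
\Big\|u-\sum_{l=3}^k\delta^lu^{(l)}\Big\|_k\le\delta^k .
\]
\end{thm}

The linearized problem reduces to a symmetric, non-elliptic operator $L$ on $\Sp$. Two independent facts are used to invert it. The small eigenvalues of elliptic regularizations of $L$ decrease with $\delta$, which gives $L^2$ bounds for most $\delta$. This is a version of the eigenvalue variation argument, see for instance \cite{BB}. Moreover, there is an elliptic operator $Q$ for which $LQ-Q\tr L$ is smoothing to high order. It is found by averaging symbols along periodic flows, in the spirit of \cite{Wei} and of the descent method in \cite{IP}. The operator $Q$ turns the $L^2$ bounds into tame estimates. All constants are allowed to grow like powers of $1/\delta$, because we start from an approximate solution of arbitrarily high order.

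\begin{rem}
A fluid particle feels the tide at the frequencies $m(1-\kappa_i)\Omega$, $m\neq0$. Condition \eqref{eq:kappa} says that none of them lies in the band $[-2|\kappa_i|\Omega,2|\kappa_i|\Omega]$ of inertial waves. It is also the complement of the usual frequency range of the elliptical instability for weak tides \cite{BBO}.
\end{rem}

\begin{rem}
Separations are removed to avoid resonances of the type \eqref{eq:divisors}. We make no claim about the removed separations, about spins outside \eqref{eq:kappa}, or about uniqueness and stability.
\end{rem}

\section{Preliminary results}\label{sec:pre}

Functions and operators below are families depending on $u\in\X$ and $\delta>0$. We say that $(u,\delta)$ is \emph{$\nu$-small} if $\|u\|_\nu,\delta\le1/\nu$. The integer $\nu$ may depend on the family. Only finitely many families enter the proof of Proposition \ref{pro:inv}, so one value of $\nu$ will serve for all of them.

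A function $f$ on $B$, on $\Sp$ or on the unit cotangent bundle of $\Sp$ is \emph{tame} if there is $\nu$ such that $\|f\|_s\le K_s(1+\|u\|_{s+\nu})$ for all $s\geq0$ and all $\nu$-small $(u,\delta)$. A homogeneous symbol is tame if its restriction to $|\xi|=1$ is.

Let $T_1,T_2,T_3=T$ generate the rotations about the three axes, and put
\[
\Lambda=\Big(1-\sum_j\Lie_{T_j}^2\Big)^{1/2},\qquad |f|_s=\|\Lambda^sf\|_0 .
\]
On $\Sp$ this is the $H^s$ norm. On $B$ it measures angular derivatives only. The operator $\Lambda$ commutes with $\Pi_0$, with $Z$, and with every operator that commutes with all rotations.

Consider operators between spaces of functions or vector fields on $B$ or $\Sp$, and let $k,s\in\frac12\Z$. We say that $R$ has \emph{order $k$} if the following two conditions hold.
\begin{enumerate}
\item[(a)] For each $s$ there is $\nu$ such that $|Rf|_s\le K|f|_{s+k}$ for $\nu$-small $(u,\delta)$.
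\item[(b)] There is $\nu$ such that, for $\nu$-small $(u,\delta)$ and all $s\ge0$,
\begin{equation}\label{eq:tame}
|Rf|_s\le K_s\big(|f|_{s+k}+\|u\|_{s+\nu}|f|_\nu\big).
\end{equation}
\end{enumerate}
Write $\ad R=\Lie_TR-R\Lie_T$. We denote by $\cO^k$ the space of all $R$ such that $\ad^jR$ and $\ad^jR\tr$ have order $k$ for every $j\ge0$. Then $\cO^k\cO^l\subset\cO^{k+l}$. The space $\cO^0$ contains $\Pi_0$, $Z$ and multiplication by tame functions.

Fix a quantization $\Op$ on $\Sp$ by means of charts, cutting symbols off near $\xi=0$. We denote by $\Psi^k$ the space of operators on $\Sp$ that have an expansion
\[
P-\sum_{j<l}\Op(p_j)\in\cO^{k-l}\qquad\text{for all }l\in\N,
\]
with $p_j$ tame and homogeneous of degree $k-j$. The principal symbol of $T$ is $im$, where
\[
m(z,\xi)=Jz\cdot\xi .
\]
We write $\partial_t=\{m,\cdot\}$ for the derivative along the rotations $e^{tJ}$, lifted to $T^*\Sp$. The operators $\Pi_0$ and $Z$ act on symbols by \eqref{eq:Z}.

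\begin{lem}\label{lem:calc}
We have $\Psi^k\subset\cO^k$ and $\Psi^k\Psi^l\subset\Psi^{k+l}$. The classes $\Psi^k$ are preserved by transposition, by $\ad$, by conjugation with the reflection, and by averaging over the rotations $e^{tJ}$. If $P,Q$ have principal symbols $p,q$, then
\[
PQ,\quad[P,Q],\quad P\tr,\quad\ad P\qquad\text{have principal symbols}\qquad pq,\quad-i\{p,q\},\quad p(z,-\xi),\quad\partial_tp .
\]
If $1/p$ is tame, then $P$ has an inverse in $\Psi^{-k}$ modulo $\Psi^{-l}$, for any $l$.
\end{lem}

\begin{proof}
Apart from \eqref{eq:tame}, this is the classical calculus \cite[Section 18.1]{Hor}. In a chart, each term of a symbolic expansion is a product of finitely many derivatives of the given symbols, and so it is tame. Each remainder is a linear or bilinear expression in the symbols, say $R(p,q)$ of order $k'$. Its norm from $H^{s+k'}$ to $H^s$ is bounded by $C\|p\|_\nu\|q\|_\nu$ with $\nu=\nu(s)$, which gives (a). Translation invariance of the calculus in the chart gives
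\[
\partial_xR(p,q)=R(\partial_xp,q)+R(p,\partial_xq)+R(p,q)\partial_x .
\]
We iterate this identity, use the bounds for $s=0$ and $s=\frac12$ only, and interpolate. This gives \eqref{eq:tame} with $\nu$ independent of $s$. The same argument applies to $\Op(p)$ itself and to transposes.
\end{proof}

\begin{lem}\label{lem:pot}
The potentials
\[
\int_{B_i}\frac{f(z')\,dz'}{|\Phi(z)-\Phi(z')|},\qquad \int_{\Sp_i}\frac{h(z')\,dS(z')}{|\Phi(z)-\Phi(z')|}
\]
are smooth tame maps of $(\Phi,f)$ and $(\Phi,h)$ with values in $C^\infty(B_i)$. As an operator on $\Sp_i$, the second one belongs to $\Psi^{-1}$, and it is a Lipschitz function of $\Phi\in C^1$ in the operator norm of $L^2$. In particular, $\F$ is a smooth tame map near $(0,0)$.
\end{lem}

\begin{proof}
Extend $\Phi-\mathrm{id}$ to a compactly supported map on $\R^3$ by a fixed linear extension operator. Both potentials solve a transmission problem across $\Sp_i$ for the operator $\dv(\det D\Phi\,(D\Phi\tr D\Phi)^{-1}\nabla\,\cdot\,)$. The first claim follows from the $H^s$ estimates for this uniformly elliptic problem and for its derivatives with respect to $\Phi$.

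In a chart of $\Sp_i$, Taylor's formula expands the kernel into terms that are homogeneous in $z-z'$ of degrees $-1,0,1,\dots$, each of them a polynomial divided by an odd power of $|D\Phi(z)(z-z')|$. Their Fourier transforms are tame symbols of degrees $-1,-2,\dots$. The remainder has as many bounded derivatives as we wish, and so do its derivatives along $\partial_z+\partial_{z'}$, with tame bounds. Hence the operator is in $\Psi^{-1}$. Finally, the kernels for two maps $\Phi,\tilde\Phi$ differ by at most $C\|\Phi-\tilde\Phi\|_{C^1}|z-z'|^{-1}$.
\end{proof}

When $\kappa\neq0$ we will meet operators that are not pseudodifferential but have an expansion in inverse powers of $T$. Let $\cA^k$ be the largest linear space of operators on $\Sp$ with
\begin{equation}\label{eq:A}
\cA^k\subset\cO^k,\qquad \cA^kT\subset\Psi^kT+\cA^k .
\end{equation}
It exists because sums of spaces with this property have the property again.

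\begin{lem}\label{lem:A}
We have $\Psi^k\subset\cA^k\subset\cA^{k+1}$ and $\cA^k\cA^l\subset\cA^{k+l}$. The space $\cA^k$ is preserved by $\ad$, by transposition and by conjugation with the reflection.
\end{lem}

\begin{proof}
In each case we check \eqref{eq:A} for the span of the operators in question. This is immediate for the two inclusions in the first chain and for the reflection. Let $RT=PT+R_1$ and $R'T=P'T+R_1'$ as in \eqref{eq:A}. The remaining claims follow, in this order, from
\begin{align*}
(\ad R)T&=(\ad P)T+\ad R_1,\\
R\tr T&=P\tr T+(\ad P-R_1-\ad R)\tr,\\
RR'T&=PP'T+(P-R)\ad P'+R_1P'+RR_1' .\qedhere
\end{align*}
\end{proof}

\section{Fr\'echet derivative of the main problem}\label{sec:der}

\subsection{Computation of the derivative}

Let $g=D\Phi\tr D\Phi$ and $\varpi=(1-\Pi)\dd\alpha$. The two-form $\varpi$ is axisymmetric and vanishes where $\kappa=0$. We write $\varpi Y$ for the contraction $i_Y\varpi$. At $u=0$ we have $g=1$ and $\varpi=2\kappa\,\dd z_1\wedge\dd z_2$. Define the symmetric kernel
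\[
\mathsf k(z,z')=\cW''(\Phi(z),\Phi(z'))-|\Phi(z)-\Phi(z')|^{-1},
\]
where the last term is present only if $z,z'$ lie in the same ball. On $\Sp$ we put
\[
a=\partial_n\cB,\qquad A_1h=ah+\int_\Sp\mathsf k(\cdot,z')h(z')\,\rho\,dS(z').
\]
We describe a variation $\dot u=(\dot\Phi,\dot\phi,\dot\sigma)$ by the quantities
\begin{equation}\label{eq:good}
Y=(D\Phi)^{-1}\dot\Phi,\qquad\psi=\dot\phi-\alpha(Y),\qquad w=[\tau,Y]+\dot\sigma T,\qquad h=Y\cdot n|_\Sp .
\end{equation}
The function $\psi$ is the good unknown of Alinhac \cite{Ali}.

\begin{lem}\label{lem:der}
We have
\begin{equation}\label{eq:der}
D_u\F\,\dot u=\begin{pmatrix}\dv Y\\ \Pi(gw+\varpi Y-\dd\psi)\\ \Pi_*\big(A_1h+\eps\tau\psi-\int_B\mathsf k\,\dv Y\,\rho\,dz'\big)\end{pmatrix}
+\begin{pmatrix}Y\F_1\\ \Pi\,i_Y\dd\F_2\\ \Pi_*\big((Y-hn)\F_3+\eps(\Lie_\tau\F_2)(Y)-\eps\dot\sigma\F_2(T)\big)\end{pmatrix}.
\end{equation}
\end{lem}

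\begin{proof}
The variation of $\det D\Phi$ is $\dv(Y\det D\Phi)$, which gives the first line. Since $\dot\Phi=Y\Phi$, we have $\dot W=YW+w\Phi$. Hence
\[
\dot\alpha=\Lie_Y\alpha+gw=gw+i_Y\dd\alpha+\dd(\alpha(Y)).
\]
The second line follows because $\dd\alpha=\varpi+\dd\F_2$.

The variation of the first two terms of \eqref{eq:B} is their derivative along $Y$ plus $\int_BY\cdot\nabla_{z'}\mathsf k\,\rho\,dz'$, and we integrate this by parts. The variation of $\tau\phi-\frac12|W|^2$ is
\[
\dot\sigma T\phi+\tau\psi+\tau(\alpha(Y))-\tfrac12Y|W|^2-\alpha(w)
=\tau\psi+(\Lie_\tau\alpha)(Y)-\tfrac12Y|W|^2-\dot\sigma\F_2(T),
\]
where we used that $\dot\sigma=0$ unless $\Pi=1$. Moreover $\Lie_\tau\alpha=\dd(\tau\phi)+\Lie_\tau\F_2$. The derivatives along $Y$ add up to $Y\cB$, which equals $ah+(Y-hn)\F_3$ on $\Sp$.
\end{proof}

The second column of \eqref{eq:der} is bilinear in $\F$ and $\dot u$. As in Zehnder's method \cite{Zeh}, it is therefore enough to invert the first column.

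\subsection{The interior problem}

On vector fields in $B$ we consider the operator
\[
\sM=\Pi\,(g+\sigma^{-1}\varpi Z)\,\Pi .
\]
It is symmetric, since $\varpi$ and $Z$ are skew and commute. At $u=0$ the norm of $\sigma^{-1}\varpi Z$ is at most $2|\kappa|/|\kappa-1|$. By \eqref{eq:kappa}, we get for small $u$
\begin{equation}\label{eq:coercive}
C^{-1}\Pi\le\sM\le C\,\Pi .
\end{equation}
Let $\mathbb P$ be the orthogonal projection onto divergence free fields tangent to $\Sp$. It commutes with all rotations. Let $\sG$ be the inverse of $\mathbb P\sM\mathbb P$ on the range of $\Pi\mathbb P$, extended by zero on the orthogonal complement.

\begin{lem}\label{lem:int}
Let $f,f',f''$ be smooth and in the range of $\Pi$, with $\int_{B_i}f'=\int_{\Sp_i}f''$. Then
\begin{equation}\label{eq:int}
\sM w=\dd\psi+f,\quad\dv w=f'\quad\text{in }B,\qquad w\cdot n=f''\quad\text{on }\Sp
\end{equation}
has a unique solution $(w,\psi)$ in the range of $\Pi$ with $\int_{\Sp_i}\psi=0$. It is a smooth tame function of $(u,f,f',f'')$. Moreover $\sG\in\cO^0$.
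\end{lem}

\begin{proof}
Let $w^0$ be the gradient field with divergence $f'$ and normal component $f''$. The unique $L^2$ solution is $w=w^0+\sG(f-\sM w^0)$.

For the regularity, replace every field $w$ by $\tilde w(z,t)=((e^{tJ})^*w)(z)$. Then $\Pi$ and $Z$ act in the variable $t$ only, and $\sM$ becomes multiplication by a smooth function $\tilde\sM(z)$ with values in the bounded operators on $\Pi L^2(\R/2\pi\Z;\R^3)$. The argument for \eqref{eq:coercive} shows that $\tilde\sM(z)$ is uniformly positive. So \eqref{eq:int} becomes the Neumann problem for
\[
\dv\big(\tilde\sM^{-1}(\nabla\tilde\psi+\tilde f)\big)=\tilde f',
\]
a uniformly elliptic equation for a function of $z$ with values in a Hilbert space. The method of difference quotients applies without change. With interpolation it gives tame estimates in $H^s(B;L^2_t)$, and the norm of $\tilde w$ in this space is equivalent to $\|w\|_s$. Derivatives with respect to $u$ solve problems of the same form.

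For the last claim let $w=\sG f$ and $s\geq1$. Since $\Lambda$ commutes with $\mathbb P$, $\Pi$ and $Z$, \eqref{eq:coercive} and the commutator estimate on each sphere $|z|=r$ give
\[
|w|_s\le C|f|_s+C\|[\Lambda^s,\sM]w\|_0\le C|f|_s+C_s\big(|w|_{s-1}+\|u\|_{s+\nu}|w|_0\big).
\]
Interpolation yields \eqref{eq:tame}. Negative indices follow from $\sG\tr=\sG$. Finally, $\ad\sG=-\sG(\ad\sM)\sG$.
\end{proof}

For a function $h$ on $\Sp$ we define $\cN h=\psi|_\Sp$, where $\psi$ solves \eqref{eq:int} with data $(0,0,\Pi\Pi_*h)$. Let $\sH h$ be the gradient of a harmonic function with normal derivative $\Pi_*h$. Expanding in spherical harmonics, we see that $\sH\in\cO^{-1/2}$. Also $\sH\tr\dd\psi=\Pi_*(\psi|_\Sp)$. If $w=\Pi w$ is any divergence free field with $w\cdot n=\Pi\Pi_*h$, then the solution of \eqref{eq:int} is $w-\sG\sM w$. Therefore
\begin{equation}\label{eq:N}
\cN h=\sH\tr(1-\sM\sG)\sM w,\qquad\langle\cN h,h\rangle=\min_w\,\langle\sM w,w\rangle\simeq\|\Pi\Pi_*h\|_{-1/2}^2,
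\end{equation}
where $h$ is real in the second formula and the minimum is over all such $w$. Taking $w=\Pi\sH h$ shows that $\cN$ is symmetric and belongs to $\cO^{-1}$.

\subsection{Reduction to the boundary}

Let $\Pi_\sharp$ be the orthogonal projection onto the span of $1,z_2,z_3$ on each $\Sp_i$. We define
\begin{equation}\label{eq:L}
L=A+\eps\,\tau\cN\tau,\qquad A=\Pi_*A_1\Pi_*+\Pi_\sharp .
\end{equation}
The operator $L\in\cO^1$ is real and symmetric. It commutes with $\Pi_*$ and with the two reflections $z_2\mapsto-z_2$ and $z_3\mapsto-z_3$. The term $\Pi_\sharp$ vanishes on even functions of mean zero. It is included so that we can study $L$ on all functions.

\begin{pro}\label{pro:red}
Suppose that $L$ is bijective on $C^\infty(\Sp)$. Then there is a linear map $\cR:\Y\to\X$ such that the first column of \eqref{eq:der} equals $f$ for $\dot u=\cR f$. It is obtained by composing $L^{-1}$ with smooth tame maps.
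\end{pro}

\begin{proof}
Let $h^0$ be locally constant with $\int_{\Sp_i}h^0=\int_{B_i}f_1$. Let $\psi^0$ be given by \eqref{eq:int} with data $(f_2,\tau f_1,0)$. Put
\[
h=h^0+L^{-1}\Big(f_3-\Pi_*\big(A_1h^0+\eps\tau\psi^0-\textstyle\int_B\mathsf kf_1\,\rho\,dz'\big)\Big).
\]
The function $h-h^0$ is even and has mean zero. Let $(w,\psi)$ solve \eqref{eq:int} with data $(f_2,\tau f_1,\tau h)$. Then $w$ and $\psi$ are odd, and $\psi=\psi^0+\cN\tau h$ on $\Sp$. It remains to find $Y$ and $\dot\sigma$.

An odd axisymmetric field is parallel to $T$. Thus $\Pi_0w=\theta T$, where
\[
\theta(z)=\int_0^1\partial_1(\Pi_0w)_2(\lambda z_1,z_2,z_3)\,d\lambda
\]
is smooth and axisymmetric. Let $Y^0$ be the gradient field with $\dv Y^0=\Pi_0f_1$ and $Y^0\cdot n=\Pi_0h$. Define
\[
Y^1=\sigma^{-1}Zw,\qquad Y=Y^0+Y^1+\sigma^{-1}Z(Y^1\sigma)\,T,\qquad\dot\sigma=\theta+Y^0\sigma .
\]
Both $Y$ and $\dot\sigma$ are even. The identity $[\tau,Y]=\sigma\Lie_TY-(Y\sigma)T$ gives $[\tau,Y]+\dot\sigma T=w$. Taking the divergence and the normal component, we get $\tau(\dv Y-f_1)=0$ and $\tau(Y\cdot n-h)=0$. Since $\Pi_0Y=Y^0$, it follows that $\dv Y=f_1$ and $Y\cdot n=h$.

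Where $\kappa\ne0$ we have $\dot\sigma=0$ and $\Pi Y=\sigma^{-1}Zw$. Where $\kappa=0$ we have $\varpi=0$. In both cases $\Pi(gw+\varpi Y)=\sM w$. So all three equations hold, and we recover $\dot u\in\X$ from \eqref{eq:good}.
\end{proof}

\begin{lem}\label{lem:pos}
For small $(u,\delta)$ we have $A\geq C^{-1}$ on $L^2(\Sp)$, and $A$ is a Lipschitz function of $(u,\delta)\in H^\nu\times\R$ in the operator norm. At $(u,\delta)=(0,0)$ the operator $L=A$ is bijective on $C^\infty(\Sp)$.
\end{lem}

\begin{proof}
The Lipschitz property follows from Lemma \ref{lem:pot}, so we only need to consider the point $(0,0)$. There $V$ is locally constant and $a=\frac43\pi\rho_ir_i$. Apart from the term with $\cW''$, the operator $A_1$ acts on spherical harmonics of degree $l$ on $\Sp_i$ as multiplication by
\begin{equation}\label{eq:mult}
\frac{4\pi\rho_ir_i}{3}\Big(1-\frac3{2l+1}\Big).
\end{equation}
This is zero for $l=1$ and uniformly positive for $l\geq2$. By \eqref{eq:zeta0}, the kernel $\cW''$ adds to the quadratic form the term $|\mathsf A\dot b|^2$, where $\dot b_i=M_i^{-1}\int_{\Sp_i}z_1h\,\rho\,dS$ for a fluid body and $\dot b_2=-M_1\dot b_1/M_2$ for the particle. This term is positive on the span of the functions $z_1|_{\Sp_i}$. On the remaining harmonics of degree at most one, $A$ is the identity.
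\end{proof}

\subsection{Structure of the boundary operator}

We use Poisson operators as in \cite{BdM}, keeping track of tame bounds. Near $\Sp_i$ let $x$ be local angular coordinates and $y=r_i-|z|$. Let $\lambda(x,\xi)$ be the root with positive real part for which $e^{ix\cdot\xi-y\lambda}$ solves $\dv(g^{-1}\nabla\,\cdot\,)=0$ at principal order, with coefficients frozen at $(x,0)$. An \emph{elementary operator of degree $k$} maps functions on $\Sp$ to functions or vector fields on $B$ and is given, up to cutoffs, by a symbol
\[
y^jq(x,\xi)\,e^{-y\lambda(x,\xi)},\qquad q\text{ tame and homogeneous of degree }k+j .
\]
This is a symbol of order $k-\frac12$ with values in $L^2(dy)$. By the proof of Lemma \ref{lem:calc}, the operator lies in $\cO^{k-1/2}$.

Let $\mathscr P$ be the space of operators that are, for every $l$, a finite sum of elementary operators of degrees $0,-1,-2,\dots$ plus an element of $\cO^{-l}$. Taylor expansion in $y$ shows that $\mathscr P$ is preserved by multiplication with tame functions. It is also preserved by $\ad$, since $\partial_x$ preserves the degree and $\partial_\xi$ lowers it by one.

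\begin{lem}\label{lem:Poisson}
Let $\cG\in\mathscr P$ and $\beta\in\{0,1\}$. Define the operators $\cY,\Theta$ by
\[
g\,\cY h+\cG h=\dd\Theta h,\qquad\dv\cY h=0,\qquad\cY h\cdot n=\beta\Pi_*h,\qquad\textstyle\int_{\Sp_i}\Theta h=0 .
\]
Then $\cY\in\mathscr P$ and $\Theta|_\Sp\in\Psi^{-1}$. If $\cG=0$ and $\beta=1$, the principal symbol $\mathsf n$ of $\Theta|_\Sp$ is positive, satisfies $\mathsf n(z,-\xi)=\mathsf n(z,\xi)$, depends smoothly on $g(z)$, and equals $|\xi|^{-1}$ for $g=1$.
\end{lem}

\begin{proof}
Replace $\cG$ by a finite sum of elementary operators. We seek $\Theta$ as a sum of elementary operators of degrees $-1,-2,\dots$ and put $\cY=g^{-1}(\dd\Theta-\cG)$. At each degree we must solve an ordinary differential equation in $y$ of second order, with constant coefficients and a conormal condition at $y=0$. Its right side is a polynomial times $e^{-y\lambda}$. The unique decaying solution has the same form, and its coefficients are obtained from the data by algebraic operations. So they are tame.

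After finitely many steps the errors in all three equations lie in $\cO^{-l}$, with $l$ as large as we wish. We remove them by the solution formula in the proof of Lemma \ref{lem:int}, used with $\Pi=1$ and $\varpi=0$. This changes $\cY$ and $\Theta|_\Sp=\sH\tr\dd\Theta$ by elements of $\cO^{-l}$. The first step of the construction gives
\[
\mathsf n=\big(g^{-1}(n,n)\,g^{-1}(\xi,\xi)-g^{-1}(n,\xi)^2\big)^{-1/2}.\qedhere
\]
\end{proof}

\begin{pro}\label{pro:struct}
There is $P_2\in\Psi^{-1}$ with principal symbol $\sigma^2\mathsf n$ such that
\[
L\in a+\eps P_2T^2+\Psi^{-1}T+\cA^{-1}.
\]
\end{pro}

\begin{proof}
Let $\cY_0,\Theta_0$ be given by Lemma \ref{lem:Poisson} with $\cG=0$ and $\beta=1$. For $j\geq1$ let $\cY_j,\Theta_j$ be given by the same lemma with $\beta=0$ and
\[
\cG_j=g\ad\cY_{j-1}+\sigma^{-1}\varpi\cY_{j-1}\in\mathscr P .
\]
Put $N_j=\Theta_j|_\Sp\in\Psi^{-1}$. On a body with $\kappa_i=0$ we have $\cN=N_0$.

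Consider a body with $\kappa_i\neq0$. For $l\geq1$ let $Y=\sum_{j<l}\cY_jT^{l-1-j}h$ and $w=\Lie_TY$. Then $w=\Pi w$ is divergence free and $w\cdot n=T^lh$. Since $Zw=\Pi Y$, the definition of $\cG_j$ gives
\[
\sM w=\Pi\big(g\Lie_TY+\sigma^{-1}\varpi Y\big)=\dd\,\Pi\sum_{j<l}\Theta_jT^{l-j}h+\Pi\cG_lh .
\]
We insert this in \eqref{eq:N} and use that $\sG$ vanishes on gradients:
\[
\cN T^l=(1-\Pi_0)\sum_{j<l}N_jT^{l-j}+\sH\tr(1-\sM\sG)\Pi\cG_l .
\]
The last term is in $\cO^{-1}$, and so is $\Pi_0N_jT^k=(-1)^k\Pi_0\ad^kN_j$. Thus $R_l=\cN T^l-\sum_{j<l}N_jT^{l-j}$ lies in $\cO^{-1}$ for all $l\geq0$. Since $R_lT=N_lT+R_{l+1}$, the span of the $R_l$ satisfies \eqref{eq:A}, and $R_l\in\cA^{-1}$.

On every body we thus have $\cN\in\cA^{-1}$ and
\[
T\cN T=\cN T^2+(\ad\cN)T\in N_0T^2+\Psi^{-1}T+\cA^{-1}.
\]
Finally $\sigma$ commutes with $T$, and $A-a\in\Psi^{-1}$ by Lemma \ref{lem:pot}. The claim follows with $P_2=\sigma N_0\sigma$.
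\end{proof}

\section{Invertibility of the linearized operator}\label{sec:inv}

This section is devoted to the following statement.

\begin{pro}\label{pro:inv}
There is $\nu\in\N$ with the following property. Let $0<\delta_0,\gamma\le1/\nu$, let $I\subset[\delta_0/2,\delta_0]$ be closed, and let $u:I\to\X$ satisfy $\|u\|_{\nu,I}\le1/\nu$. Then there is a closed set $I'\subset I$ with $|I\setminus I'|\le\gamma$ on which $L=L(u(\delta),\delta)$ is bijective on $C^\infty(\Sp)$. For all $s\in\N_0$,
\begin{equation}\label{eq:inv}
\|L^{-1}f\|_{s,I'}\le C_s(\gamma\delta_0)^{-C_s}\big(\|f\|_{s+\nu,I'}+\|u\|_{s+\nu,I'}\|f\|_{\nu,I'}\big).
\end{equation}
The constants $C_s$ do not depend on $u$, $I$, $\gamma$ or $\delta_0$.
\end{pro}

\subsubsection*{Removal of resonant separations}

\begin{lem}\label{lem:eig}
In the situation of Proposition \ref{pro:inv} there is a closed set $I'\subset I$ with $|I\setminus I'|\le\gamma$ such that, for $\delta\in I'$, $N\geq1$ and $h\in H^{12}(\Sp)$,
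\begin{equation}\label{eq:star}
\|h\|_0\le C\gamma^{-1}N^5\big(\|Lh\|_0+N^{-12}\|h\|_{12}\big).
\end{equation}
\end{lem}

\begin{proof}
It suffices to consider $N=1,2,4,\dots$. The operator $L_N=L+N^{-12}\Lambda^{12}$ is self-adjoint on $H^{12}$ and has compact resolvent. Let $\lambda_1(\delta)\le\lambda_2(\delta)\le\dots$ be its eigenvalues, which are continuous on $I$. Since $L\geq-C\Lambda$ and $\Lambda$ has $O(N^4)$ eigenvalues below $CN^2$, the min-max principle gives $\lambda_j>1$ on $I$ for all $j>CN^4$.

For real $h$ we have $\langle Lh,h\rangle=\langle Ah,h\rangle-\eps\,\mathfrak q_\delta(h)$, where $\mathfrak q_\delta(h)=\langle\cN\sigma Th,\sigma Th\rangle\simeq\|Th\|_{-1/2}^2$. Let $\delta$ and $\delta'=(1+\theta)\delta$ belong to $I$, with $0<\theta\le1$. The operator $\sM$ and the function $\sigma$ are Lipschitz in $\delta$. So \eqref{eq:coercive} and the minimum formula in \eqref{eq:N} give $\mathfrak q_{\delta'}\geq(1-C\delta\theta)\mathfrak q_\delta$. Since $\eps'=(1+\theta)^3\eps$ and $\delta_0$ is small, we get $\eps'\mathfrak q_{\delta'}\geq(1+\theta)\eps\,\mathfrak q_\delta$. With Lemma \ref{lem:pos}, this yields the inequality of quadratic forms
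\[
L_N(\delta')\le(1+\theta)L_N(\delta)-\theta\big(A(\delta)+N^{-12}\Lambda^{12}\big)+C\delta\theta\le(1+\theta)L_N(\delta)-\theta/C .
\]
Hence $\lambda_j(\delta')\le(1+\theta)\lambda_j(\delta)-\theta/C$. It follows that the relatively open set $\{\delta\in I:|\lambda_j(\delta)|<\gamma N^{-5}\}$ has diameter at most $C\delta_0\gamma N^{-5}$. We remove these sets for all $j$ and $N$. Their total measure is at most $C\delta_0\gamma\sum_NN^{-1}\le\gamma$. On the remaining set $\|h\|_0\le\gamma^{-1}N^5\|L_Nh\|_0$.
\end{proof}

\subsubsection*{Reduction to a pseudodifferential operator}

The operator $L$ fails to be elliptic on
\[
\Sigma=\{(z,\xi)\in T^*\Sp:\ \xi\neq0,\ m(z,\xi)=0\}.
\]
Over $\Sp_i$, the set $\Sigma\cap\{|\xi|=1\}$ is a smooth torus, parametrized bijectively by
\[
z=r_i(\sin\vartheta\cos t,\ \sin\vartheta\sin t,\ \cos\vartheta),\qquad\xi=r_i^{-1}\partial_\vartheta z,\qquad(t,\vartheta)\in(\R/2\pi\Z)^2 .
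\]
In these coordinates $\{m,\cdot\}=\partial_t$ and $\{|\xi|,\cdot\}=r_i^{-1}\partial_\vartheta$. The reflection acts by $(t,\vartheta)\mapsto(-t,\vartheta)$, and the map $\xi\mapsto-\xi$ acts by $(t,\vartheta)\mapsto(t+\pi,-\vartheta)$.

The differential of $m$ does not vanish on $\Sigma$, even over the poles. So a tame symbol that vanishes on $\Sigma$ is $m$ times a tame symbol. For $k\in\Z$ we define
\[
\cF^k=\Psi^k,\qquad\cF^{k-1/2}=\Psi^{k-1}T+\Psi^{k-1}.
\]
Then $\cF^{k-1/2}$ consists exactly of the elements of $\Psi^k$ whose principal symbol vanishes on $\Sigma$. We also put
\[
\pp=\frac{a}{\eps\sigma^2\mathsf n}.
\]
This symbol is positive and homogeneous of degree one. It is invariant under the reflection and under $\xi\mapsto-\xi$.

\begin{lem}\label{lem:classical}
For each $l\in\N$ there are $F\in1+\cO^{-1}$, $F_0\in\Psi^{1/2}$ with principal symbol $(\sigma^2\mathsf n)^{-1/2}$, and $P\in\Psi^1$ such that
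\[
(FF_0)\tr L\,(FF_0)-\eps\sL\in\cO^{-l},\qquad\sL:=T^2+P .
\]
The operator $P$ is symmetric and commutes with the reflection. Its principal symbol equals $\pp$ on $\Sigma$.
\end{lem}

\begin{proof}
Let $\mathscr M=a+\eps P_2T^2+\Psi^{-1}T+\Psi^{-1}$. Since $\Psi^{-2}T^2\subset\Psi^{-1}T$, this affine space depends only on the principal symbol of $P_2$. It is preserved by transposition and by the reflection.

Consider a symmetric operator in $\mathscr M+\cA^{-k}$, $k\geq1$, that commutes with the reflection. By averaging we can write it as $L_1+R$, where $L_1\in\mathscr M$ and $R\in\cA^{-k}$ both have these two properties. Let $F_1=1-\frac12a^{-1}R$. In the expansion of $F_1\tr(L_1+R)F_1-L_1$, the terms that are linear in $R$ and do not contain $L_1-a$ cancel. Each remaining term contains $R$ twice, or contains $R$ and one factor $L_1-a$. By Lemma \ref{lem:A} and \eqref{eq:A}, these terms lie in
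\[
\cA^{-k-1}T^2+\cA^{-k-1}T+\cA^{-k-1}\subset\Psi^{-1}T+\cA^{-k-1}.
\]
Hence $F_1\tr(L_1+R)F_1\in\mathscr M+\cA^{-k-1}$. We start from Proposition \ref{pro:struct} and repeat this step $l$ times. We obtain $F$ with $F\tr LF\in L_1+\cO^{-l-1}$, where $L_1\in\mathscr M$ is symmetric and commutes with the reflection.

Choose $F_0$ with the stated principal symbol and commuting with the reflection. Then
\[
F_0\tr L_1F_0\in F_0\tr aF_0+\eps T^2+\cF^{1/2},
\]
and we define $P$ by $F_0\tr L_1F_0=\eps(T^2+P)$.
\end{proof}

\subsubsection*{An almost commuting elliptic operator}

Define the symbols
\[
\mathsf j=\Pi_0\sqrt\pp,\qquad q_0=\eps\mathsf j^2+m\,\pp^{-1/2}Z\{\sqrt\pp,\eps\mathsf j^2\}.
\]
The symbol $q_0$ is real, tame and homogeneous of degree one. It is invariant under the reflection and under $\xi\mapsto-\xi$. It depends only on $\eps\pp$, and it equals $a\sigma^{-2}|\xi|$ at $(u,\delta)=(0,0)$. Hence $q_0\geq|\xi|/C$ for small $(u,\delta)$.

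\begin{lem}\label{lem:Q}
There is $Q\in\Op(q_0)+\cO^0$ such that $LQ-Q\tr L\in\cO^{-12}$.
\end{lem}

\begin{proof}
We first treat $\sL$ in place of $L$. Write
\[
\cE(Q)=\sL Q-Q\tr\sL=[\sL,Q]+(Q-Q\tr)\sL ,
\]
and note that $\cE(Q)\tr=-\cE(Q)$. For $k\in\frac12\Z$ we say that \emph{level $k$ is reached} if some $Q\in\Psi^1$ with principal symbol $q_0$ commutes with the reflection and satisfies $\cE(Q)\in\cF^k$.

\emph{Step 1: Multiples of $\sL$ can be discarded.} Suppose that $Q$ has principal symbol $q_0$ and that $\cE(Q)=G+D\sL$ with $G\in\cF^k$ and $D\in\Psi^0$. By antisymmetry,
\[
\cE(Q)=\tfrac12(G-G\tr)+\tfrac12(D\sL-\sL D\tr),\qquad\text{so}\qquad\cE(Q+\tfrac12D\tr)=\tfrac12(G-G\tr)\in\cF^k .
\]
After averaging over the reflection, level $k$ is reached.

\emph{Step 2: A commutator formula.} Let $k\le1$ be an integer. Let $q_1,q_2$ be tame symbols of degrees $k$ and $k-1$, with $\partial_tq_1=0$. Choose $Q_1\in\Psi^k$ and $Q_2\in\Psi^{k-1}$ with these principal symbols. By averaging we arrange that $\ad Q_1=0$. From $[T^2,Q_2]=2(\ad Q_2)T+\ad^2Q_2$ and $T^2=\sL-P$ we obtain
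\[
[\sL,Q_1+Q_2T]=2(\ad Q_2)\sL+[P,Q_1]-2(\ad Q_2)P-Q_2\ad P+\big(\ad^2Q_2+[P,Q_2]\big)T .
\]
The first term is in $\Psi^0\sL$, and the last one is in $\cF^{k-1/2}$. Since $\{m,q_1\}=0$, the restriction of $\{f,q_1\}$ to $\Sigma$ depends only on $f|_\Sigma$. So the sum of the three middle terms is in $\Psi^k$, with principal symbol on $\Sigma$ equal to
\begin{equation}\label{eq:coh}
-i\{\pp,q_1\}-2\pp\,\partial_tq_2-q_2\,\partial_t\pp=-2\sqrt\pp\,\Big(i\{\sqrt\pp,q_1\}+\partial_t(\sqrt\pp\,q_2)\Big).
\end{equation}
Note also that $\Pi_0\{\sqrt\pp,q_1\}=\{\mathsf j,q_1\}$.

\emph{Step 3: Level $1/2$.} Take $k=1$, $q_1=\eps\mathsf j^2$ and $q_2=-i\pp^{-1/2}Z\{\sqrt\pp,q_1\}$. Since $\{\mathsf j,q_1\}=0$, the expression \eqref{eq:coh} vanishes. The operator $Q=Q_1+Q_2T$ has principal symbol $q_0$, so $Q-Q\tr\in\Psi^0$. By Step 1, level $1/2$ is reached.

\emph{Step 4: From level $k+1/2$ to level $k$, for an integer $k\le0$.} Write $\cE(Q)\in GT+\Psi^k$, where $G\in\Psi^k$ has principal symbol $e$. The reflection commutes with $\cE(Q)$ and reverses $T$, so it changes the sign of $e$. Hence $\Pi_0e=0$ on $\Sigma$. Let $Q_1\in\Psi^k$ have principal symbol $-\frac12Ze$. Then $G+2\ad Q_1\in\cF^{k-1/2}$, and therefore
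\[
\cE(Q)+[\sL,Q_1]\in(G+2\ad Q_1)T+\Psi^k\subset\Psi^{k-1}T^2+\Psi^k\subset\Psi^{k-1}\sL+\Psi^k .
\]
We apply Step 1 to $Q+Q_1$.

\emph{Step 5: From level $k$ to level $k-1/2$, for an integer $k\le0$.} Let $e$ be the principal symbol of $\cE(Q)\in\Psi^k$. Antisymmetry gives $e(z,-\xi)=-e(z,\xi)$. Thus on $\Sigma$
\[
\Pi_0(\pp^{-1/2}e)=|\xi|^{k-1/2}e_0(\vartheta),\qquad\mathsf j=|\xi|^{1/2}\mathsf j_0(\vartheta),
\]
with $e_0(-\vartheta)=-e_0(\vartheta)$ and $\mathsf j_0(-\vartheta)=\mathsf j_0(\vartheta)>0$. We take $q_1=\mathsf j^{2k}\chi(\vartheta)$ on $\Sigma$ and extend it to a homogeneous symbol with $\partial_tq_1=0$. On $\Sigma$, the bracket of two rotation invariant functions depends only on their restrictions, and two functions of $\vartheta$ commute. Hence
\[
\{\mathsf j,q_1\}=\frac1{2r_i}\,|\xi|^{k-1/2}\,\mathsf j_0^{2k+1}\chi'(\vartheta)\qquad\text{on }\Sigma .
\]
We choose $\chi(\vartheta)=ir_i\int_0^\vartheta e_0\,\mathsf j_0^{-2k-1}$. This function is tame, and it is periodic because the integrand changes sign under $\vartheta\mapsto-\vartheta$. With this choice, the symbol
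\[
\tilde e=\tfrac12\pp^{-1/2}e-i\{\sqrt\pp,q_1\}
\]
satisfies $\Pi_0\tilde e=0$ on $\Sigma$. For $q_2=\pp^{-1/2}Z\tilde e$, the expression \eqref{eq:coh} equals $-e$ on $\Sigma$. We apply Step 1 to $Q+Q_1+Q_2T$.

\emph{Step 6: Return to $L$.} Take $l=20$ in Lemma \ref{lem:classical}, and let $\mathsf Q$ reach level $-20$. Put $\tilde F=FF_0$. By Lemma \ref{lem:calc} and a finite Neumann series for $F$, there is a two-sided inverse $\tilde F^\flat\in\cO^{-1/2}$ of $\tilde F$ modulo $\cO^{-20}$. Set $Q=\tilde F\mathsf Q\tilde F^\flat$. Conjugation by $F_0$ preserves the principal symbol and $F-1\in\cO^{-1}$, so $Q\in\Op(q_0)+\cO^0$. Modulo $\cO^{-12}$ we have $LQ=\eps(\tilde F^\flat)\tr\sL\mathsf Q\tilde F^\flat$. Subtracting the transpose gives the claim.
\end{proof}

\subsubsection*{Gain of regularity}

In the rest of this section $\delta\in I'$, and $K$, $K_s$ may also contain powers of $\gamma^{-1}$.

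\begin{lem}\label{lem:hypo}
Let $s\in\Z$, and let $(u,\delta)$ be $\nu$-small with $\nu$ large depending on $s$. If $h\in H^s$ and $Lh\in H^{s+12}$, then $h\in H^{s+1}$ and
\begin{equation}\label{eq:hypo}
\|h\|_{s+1}\le K\big(\|Lh\|_{s+12}+\|h\|_s\big).
\end{equation}
\end{lem}

\begin{proof}
Let $R=LQ-Q\tr L$. Adding a constant to $Q$ does not change $R$. By G\aa rding's inequality, after adding a constant of size $K$, the operators $Q$ and $Q\tr$ are accretive on $H^r$ for all integers $|r|\le|s|+50$. They are also elliptic. Hence, for $N\geq1$, the operators $\Xi_N=N(Q+N)^{-1}$ exist and satisfy in this range
\begin{equation}\label{eq:res}
\|\Xi_N\|_{H^r\to H^r}\le1,\qquad\|\Xi_N\|_{H^r\to H^{r+1}}\le KN,\qquad\|1-\Xi_N\|_{H^{r+1}\to H^r}\le K/N .
\end{equation}
The same bounds hold for $\Xi_N\tr$. Moreover
\begin{equation}\label{eq:rescomm}
L(Q+N)^{-1}-(Q\tr+N)^{-1}L=-(Q\tr+N)^{-1}R\,(Q+N)^{-1}.
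\end{equation}

First let $s=0$. We localize at frequency $N$ by the operator
\[
\Delta_N=\Xi_N^{12}(1-\Xi_N)^{12}=N^{12}Q^{12}(Q+N)^{-24}.
\]
It satisfies
\[
\|\Delta_N\|_{H^0\to H^{12}}\le KN^{12},\qquad\|\Delta_N\tr\|_{H^{12}\to H^0}\le KN^{-12},\qquad\|L\Delta_N-\Delta_N\tr L\|_{H^0\to H^0}\le KN^{-12}.
\]
The first two bounds follow from \eqref{eq:res}. For the third, we move $L$ through the factors of $\Delta_N$ one at a time. Each resulting term contains the factor $N^{12}$, one factor $R\in\cO^{-12}$, at most $12$ factors $Q$ or $Q\tr$, and at least $24$ resolvents.

Let $\beta=\|Lh\|_{12}+\|h\|_0$. We apply \eqref{eq:star} to $\Delta_Nh$, with $N^2$ in place of $N$:
\[
\|\Delta_Nh\|_0\le KN^{10}\big(N^{-12}+N^{-24}N^{12}\big)\beta\le KN^{-2}\beta .
\]
Interpolation with $\|\Delta_Nh\|_{12}\le KN^{12}\beta$ gives $\|\Delta_Nh\|_1\le KN^{-5/6}\beta$.

Let $\chi$ be the polynomial with $\chi(0)=0$, $\chi(1)=1$ and $\chi'(x)=C_*x^{11}(1-x)^{11}$. Since $N\partial_N\Xi_N=\Xi_N(1-\Xi_N)$ and $\Xi_N\to1$ strongly, we have
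\[
h=\chi(\Xi_1)h+C_*\int_1^\infty\Delta_Nh\,\frac{dN}N .
\]
Both terms are in $H^1$, with norm at most $K\beta$. This proves the case $s=0$.

For general $s$ we apply this case to $(Q+1)^sh$. By the definition of $R$ and \eqref{eq:rescomm}, the operator $L(Q+1)^s-(Q\tr+1)^sL$ maps $H^s$ to $H^{12}$ with norm at most $K$. The claim follows.
\end{proof}

\subsubsection*{Proof of Proposition \ref{pro:inv}}

The smallness required in Lemma \ref{lem:hypo} depends on $s$. We remove this dependence first.

Let $Q^\flat=\Op(1/q_0)$, so that $Q^\flat Q-1\in\cO^{-1}$. Choose $\nu_1\geq12$ such that \eqref{eq:tame} holds with $\nu_1$ for $Q$, $Q\tr$, $R$, $Q^\flat$ and $Q^\flat Q-1$. We take $(u,\delta)$ so small that $\|u\|_{2\nu_1+14}\le1$ and that Lemma \ref{lem:hypo} holds for $-24\le s\le\nu_1$. We claim that, for every integer $s\geq\nu_1$, the conditions $h\in H^s$ and $Lh\in H^{s+12}$ imply $h\in H^{s+1}$ and
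\begin{equation}\label{eq:ind}
\|h\|_{s+1}\le K_s\Big(\|Lh\|_{s+12}+\|h\|_s+\|u\|_{s+12+\nu_1}\big(\|h\|_{\nu_1}+\|Lh\|_{\nu_1}\big)\Big).
\end{equation}
For $s=\nu_1$ this is Lemma \ref{lem:hypo}. Assume the claim for $s$, and let $h\in H^{s+1}$ with $Lh\in H^{s+13}$. Then $Qh\in H^s$ and $LQh=Q\tr Lh+Rh\in H^{s+12}$, so the claim applies to $Qh$. Writing $h=Q^\flat Qh+(1-Q^\flat Q)h$ and using \eqref{eq:tame}, we get $h\in H^{s+2}$ and
\[
\|h\|_{s+2}\le K_s\Big(\|Lh\|_{s+13}+\|h\|_{s+1}+\|u\|_{s+12+\nu_1}\big(\|h\|_{\nu_1+1}+\|Lh\|_{\nu_1+1}\big)\Big).
\]
The induction is completed by the interpolation inequality
\[
\|u\|_{s+12+\nu_1}\|f\|_{\nu_1+1}\le C_s\big(\|u\|_{s+13+\nu_1}\|f\|_{\nu_1}+\|u\|_{2\nu_1+12}\|f\|_{s+1}\big),
\]
applied to $f=h$ and $f=Lh$.

Now let $h$ be smooth. By \eqref{eq:hypo} and interpolation, $\|h\|_{12}\le K(\|Lh\|_{24}+\|h\|_0)$. We insert this in \eqref{eq:star} and choose $N$ with $C\gamma^{-1}KN^{-7}=1/2$. This gives
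\begin{equation}\label{eq:low}
\|h\|_0\le K\|Lh\|_{24}.
\end{equation}
So $L$ is injective on $C^\infty(\Sp)$. By \eqref{eq:low}, the symmetry of $L$ and the Hahn--Banach theorem, the equation $Lh=f$ has a solution $h\in H^{-24}$ for every smooth $f$. This solution is smooth by Lemma \ref{lem:hypo} and the claim above. Thus $L$ is bijective.

From \eqref{eq:hypo} and \eqref{eq:low} we get $\|h\|_{\nu_1}\le K\|Lh\|_{\nu_1+12}$. Then \eqref{eq:ind} and interpolation yield, for each $\delta\in I'$,
\[
\|L^{-1}f\|_s\le K_s\big(\|f\|_{s+\nu}+\|u\|_{s+\nu}\|f\|_\nu\big).
\]
Finally, $L(\delta)^{-1}-L(\delta')^{-1}=L(\delta)^{-1}(L(\delta')-L(\delta))L(\delta')^{-1}$, and $(u,\delta,h)\mapsto Lh$ is a smooth tame map by Lemmas \ref{lem:pot} and \ref{lem:int}. This gives the Lipschitz part of \eqref{eq:inv}, with a larger $\nu$. \qed

\section{Proof of the main results}\label{sec:proof}

\subsubsection*{Proof of Theorem \ref{thm:F}}

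\paragraph{Step 1: Approximate solutions.} Let $u=0$. Then $W=\kappa Jz$ and $\F_1=\F_2=0$. The function $\Gamma_\delta$ is harmonic and $\nabla\Gamma_\delta(0)=0$, so the mean value property gives $\zeta=0$. It also gives, on $\Sp_i$ and with $j\ne i$,
\begin{equation}\label{eq:F0}
\F_3(0,\delta)=-\delta^3\,\Pi_*\Big(M_j\Gamma_0(z)+\tfrac12M\kappa_i^2(z_1^2+z_2^2)\Big)+O(\delta^4).
\end{equation}
In particular $\F(0,0)=0$. By Lemmas \ref{lem:der} and \ref{lem:pos} and Proposition \ref{pro:red}, the derivative $D_u\F(0,0)$ has an exact right inverse $\cR_0$. For $l\geq3$ we define recursively $u^{(l)}=-\cR_0f^{(l)}$, where $f^{(l)}\in\Y$ is the coefficient of $\delta^l$ in the Taylor expansion of $\F(\sum_{3\le j<l}\delta^ju^{(j)},\delta)$. Then, on $I_0=[\delta_0/2,\delta_0]$ and for all $l$ and $s$,
\begin{equation}\label{eq:approx}
\Big\|\F\Big(\sum_{j=3}^l\delta^ju^{(j)},\delta\Big)\Big\|_{s,I_0}\le C_{l,s}\,\delta_0^{\,l},\qquad\Big\|\sum_{j=3}^l\delta^ju^{(j)}\Big\|_{s,I_0}\le C_{l,s}\,\delta_0^2 .
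\end{equation}

\paragraph{Step 2: The iteration.} Let $S_N$ be smoothing operators on $B$ with
\[
\|S_Nf\|_{s+r}\le C_{s,r}N^r\|f\|_s,\qquad\|(1-S_N)f\|_s\le C_{s,r}N^{-r}\|f\|_{s+r}\qquad(s,r\geq0).
\]
We obtain them by extension to $\R^3$, a Fourier cutoff and averaging over $O(3)$. They then preserve $\X$.

Put $\gamma_n=2^{-n-1}\delta_0^k$, $N_0=\delta_0^{-\ell}$ and $N_{n+1}=N_n^{3/2}$, where $\ell\geq k$ is chosen below. Let $u_0$ be the sum in \eqref{eq:approx} with $l=14\ell+1$. Given $u_n$ on $I_n$, let $I_{n+1}\subset I_n$ be the set provided by Proposition \ref{pro:inv} with $\gamma=\gamma_n$. On $I_{n+1}$ we define
\[
\dot u_n=\cR(u_n,\delta)\,\F(u_n,\delta),\qquad u_{n+1}=u_n-S_{N_n}\dot u_n .
\]
In the rest of this proof $\|\cdot\|_s$ denotes the Lipschitz norm on the set where the function is defined, and we omit the argument $\delta$.

There is $\nu$ such that the following estimates hold as long as $\|u_n\|_{2\nu}\le1/\nu$, and for the last one also $\|u_{n+1}\|_{2\nu}\le1/\nu$:
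\begin{align}
\|\F(u_n)\|_s&\le C_s(1+\|u_n\|_{s+\nu}),\label{eq:nm1}\\
\|\dot u_n\|_0\le K_{n,0}\|\F(u_n)\|_\nu,\qquad\|\dot u_n\|_s&\le K_{n,s}(1+\|u_n\|_{s+2\nu}),\label{eq:nm2}\\
\|\F(u_{n+1})\|_0&\le C\big(\|\dot u_n\|_\nu^2+\|\F(u_n)\|_\nu\|\dot u_n\|_\nu+\|(1-S_{N_n})\dot u_n\|_\nu\big).\label{eq:nm3}
\end{align}
Here $K_{n,s}=C_s(\gamma_n\delta_0)^{-C_s}$. Estimate \eqref{eq:nm1} is the tameness of $\F$. Estimate \eqref{eq:nm2} follows from it and from Propositions \ref{pro:red} and \ref{pro:inv}. Estimate \eqref{eq:nm3} follows from Taylor's formula and Lemma \ref{lem:der}.

Let $s_0=\max(2\nu,k)$ and $s_1=(4\nu+30)s_0$. We fix $\ell$ so large that $K_{n,s}\le N_n^{1/2}$ for all $n$, all $s\le s_1$ and all small $\delta_0$. We claim that, for small $\delta_0$ and all $n$,
\begin{equation}\label{eq:hyp}
\|\F(u_n)\|_0\le N_n^{-14},\qquad1+\|u_n\|_{s_1+2\nu}\le N_n^{4\nu+2},\qquad\|u_n-u_0\|_{s_0}\le\sum_{j<n}N_j^{-10}.
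\end{equation}
For $n=0$ this follows from \eqref{eq:approx}. The third bound, together with \eqref{eq:approx}, guarantees the required smallness of $u_n$.

Assume \eqref{eq:hyp} for $n$. By \eqref{eq:nm1} we have $\|\F(u_n)\|_{s_1}\le CN_n^{4\nu+2}$, and interpolation gives $\|\F(u_n)\|_\nu\le N_n^{-13}$. By \eqref{eq:nm2},
\[
\|\dot u_n\|_0\le N_n^{-12},\qquad\|\dot u_n\|_{s_1}\le N_n^{4\nu+5/2}.
\]
It follows that $\|\dot u_n\|_{s_0}\le N_n^{-11}$ and $\|(1-S_{N_n})\dot u_n\|_\nu\le N_n^{-22}$. The first of these gives the third bound in \eqref{eq:hyp} for $n+1$. Next, \eqref{eq:nm3} gives $\|\F(u_{n+1})\|_0\le CN_n^{-22}\le N_{n+1}^{-14}$. Finally,
\[
1+\|u_{n+1}\|_{s_1+2\nu}\le N_n^{4\nu+2}+CN_n^{6\nu+5/2}\le N_n^{6\nu+3}=N_{n+1}^{4\nu+2}.
\]
This proves \eqref{eq:hyp}.

\paragraph{Step 3: Smoothness of the limit.} The set $I_\infty=\bigcap_nI_n$ is closed, and $|I_0\setminus I_\infty|\le\sum_n\gamma_n=\delta_0^k$. Fix any $s$. The constants $K_{n,s}$ grow only exponentially in $n$. So for large $n$, \eqref{eq:nm2} gives
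\[
1+\|u_{n+1}\|_{s+2\nu}\le N_n^{2\nu+1}(1+\|u_n\|_{s+2\nu}).
\]
Since $\prod_{j<n}N_j\le N_n^2$, we obtain $\|\dot u_n\|_s\le C(s,\delta_0)N_n^{4\nu+3}$. The exponent does not depend on $s$. Interpolating with $\|\dot u_n\|_0\le N_n^{-12}$, we see that $u_n$ converges on $I_\infty$ in every Sobolev norm. The limit $u\in\X$ solves $\F(u,\delta)=0$ and satisfies $\|u-u_0\|_k\le2\delta_0^{10k}$. The terms of $u_0$ of order larger than $k$ are $O(\delta^{k+1})$. This gives the stated estimate. \qed

\subsubsection*{Proof of Theorem \ref{thm:main}}

\paragraph{Step 1: The set of separations.} We apply Theorem \ref{thm:F} with $\delta_0=2^{-j}$ for all large $j$, and with $k=k(j)$ tending to infinity sufficiently slowly. Let $\mathcal D$ be the set of all $d=1/\delta$ obtained in this way. It is closed and satisfies the measure estimate. As $d\to\infty$ in $\mathcal D$, we have $u=\delta^3u^{(3)}+O(\delta^4)$ in every $C^k$ norm. In particular, $\Phi$ is an embedding of each ball.

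\paragraph{Step 2: The penalty vanishes.} Regard $\cB$ as a function of $x=\Phi(z)$. It is constant on the boundary of $\Phi(B_i)$, and $\mu_i$ has constant density. Hence $\int\partial_{x_1}\cB\,d\mu_i=0$. We evaluate this integral term by term in \eqref{eq:B}.

The first term contributes zero, since a body exerts no net force on itself. The second contributes the derivative of $\cW$ under translation of the fluid body. By \eqref{eq:acc}, the third contributes
\[
\eps\rho_i\int_{B_i}\big((\tau+J)^2\Phi\big)_1\,dz=-\eps M_ib_i ,
\]
because $\int_{B_i}\tau f=0$ for every $f$. In Case (A) we conclude from \eqref{eq:zeta} and \eqref{eq:zeta0} that
\[
0=\eps\zeta_i+\zeta\cdot\partial_{b_i}\zeta\quad(i=1,2),\qquad\text{that is,}\qquad(\mathsf A+O(\delta))\,\zeta=0 .
\]
In Case (B) we have $\zeta_2=-\zeta_1$, and a translation of the fluid moves the particle by the factor $-M_1/M_2$. The same computation gives $(6M_1+O(\delta))\zeta_1=0$. In both cases $\zeta=0$.

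\paragraph{Step 3: Solution of the original problem.} Define $E_i$ and $v$ by \eqref{eq:ansatz}, and put $p(c_i+\Phi)=\rho_i(\cB|_{\Sp_i}-\cB)$. As explained after \eqref{eq:B}, the system \eqref{eq:EP} holds. In Case (B), the equation $\zeta_2=0$ is the first component of \eqref{eq:Newton}, and the other two components hold by symmetry. Since $\zeta_1+\zeta_2=-M_1b_1-M_2b_2$, the center of mass is at the origin. The function $p(c_i+\Phi)$ vanishes on $\Sp_i$ and is $C^1$-close to $\frac23\pi\rho_i^2(r_i^2-|z|^2)$. So it is positive in the interior. This proves (i).

\paragraph{Step 4: Shape and internal motion.} The expansion of $v$ and of the vorticity follows from $u=O(\delta^3)$. By Proposition \ref{pro:red}, the normal displacement in $u^{(3)}$ is $-A^{-1}f^{(3)}_3$, with $A$ taken at $(0,0)$. By \eqref{eq:F0}, at $z=r_i\omega$,
\[
-f_3^{(3)}=\frac{r_i^2}{2}\Big(M_j(3\omega_1^2-1)-\frac{M\kappa_i^2}{3}(3\omega_3^2-1)\Big).
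\]
This is a spherical harmonic of degree two, on which $A$ acts as $2M_i/(5r_i^2)$ by \eqref{eq:mult}. This proves (ii).

The streamlines are the images of the orbits of $T$, and so they are closed. If $\kappa_i=0$, the inertial velocity pulls back to the exact form $\Omega\,\dd(\phi+Jc_i\cdot\Phi)$, and the vorticity vanishes. This proves (iii). \qed

\end{document}
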